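# Linear Lower Bounds for Verification Schemes on Data Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much memory an untrusted prover can save a streaming algorithm. In the annotated data streaming model, a verifier with $v$ bits of space reads the input and checks an $h$-bit proof. For many problems that need $N$ bits of space without a prover, the total cost $h+v$ drops to about $\sqrt N$. To our knowledge, no explicit problem with a deterministic $N$-space algorithm, on streams of length $\mathrm{poly}(N)$, was known to need total cost $\omega(\sqrt N)$.

We prove that iterated matrix–vector multiplication over $\mathbb F_2$ needs total cost $\Omega(N)$, which is optimal. The bound holds even if the prover knows the stream in advance. It cannot come from two-party communication, since every two-party cut of the problem has a Merlin–Arthur protocol of cost $O(\sqrt N\log N)$. For a second explicit problem, on streams of length $m$, a proof of length $m^{\Omega(1)}$ and $m^{\Omega(1)}$ passes together save only $O(\log m)$ bits over a deterministic one-pass algorithm.

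Both results rest on a new fact about many small-space algorithms running side by side. They lose track of a state that is slightly too large for any one of them, even when their combined memory is far larger than that state.

## 1 Introduction

A client that cannot store a data stream may hand it to a powerful server and ask for a proof of the answer. The *annotated data streaming model* of Chakrabarti, Cormode, McGregor and Thaler [CCMT14] measures what this buys. The client ("Verifier") reads the stream with $v$ bits of memory. The server ("Prover") supplies $h$ bits of help, which Verifier must check. Such a protocol is an *$(h,v)$-scheme*, and $h+v$ is its *total cost*. Exact frequency moments, for instance, need $\Omega(n)$ space over a universe of size $n$, but methods based on sum-check [LFKN92, AW09] bring their total cost down to $\tilde O(\sqrt n)$.

Lower bounds have stopped at the same square root. The standard argument runs $O(h)$ copies of Verifier, treats them as one algorithm of space $O(hv)$, and applies a two-party communication bound [Kla03, CCMT14]. If the problem can be solved in space $N$, this argument says nothing once $hv$ exceeds $N$. Ghosh [Gho20] closes his paper on frequency-based functions by asking for a turnstile problem whose total cost is $\omega(\sqrt N)$.

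When $N$ is read as *randomized* space, some larger lower bounds are known [CCGT14, Tha16, GS24]. They concern problems on which randomization alone already saves a great deal, and none exceeds the square root of the *deterministic* space. To our knowledge, it was open whether every deterministic polynomial-time streaming algorithm with space $N$, on streams of length $\mathrm{poly}(N)$, can be turned into a scheme of total cost $\tilde O(\sqrt N)$.

We show that no general saving is possible, not even by a constant factor in space. One of our hard problems is to count the odd frequencies in a turnstile stream that may also add one frequency to another. Storing the $n$ parities solves it. A scheme that uses $0.99n$ bits of space needs a proof of $\Omega(n)$ bits.

The result has two limits. Our hard functions depend on the order of the tokens, so we resolve the question for general streams and not for functions of the frequency vector of a plain turnstile stream. Also, our bounds are linear in the space complexity but do not exceed the square root of the stream length. They leave the barrier for two-party Merlin–Arthur (MA) communication in place.

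### 1.1 Setup and Terminology

Since we prove lower bounds, we give Verifier as much power as possible. Let $F$ be a Boolean function on streams of $m$ tokens. Prover sees the whole stream $\sigma$ in advance and writes a proof $w\in\{0,1\}^h$. Verifier then draws a private random string $R$ and makes $p$ passes over $\sigma$ with $v$ bits of memory.

At each step, Verifier's new memory is an arbitrary function of his old memory, the current token, the number of steps so far, $w$ and $R$. He finally accepts or rejects as a function of his memory, $w$ and $R$. This is a *$p$-pass $(h,v)$-scheme* for $F$ if the following hold.

- (completeness) If $F(\sigma)=1$, some $w$ is accepted with probability at least $2/3$.
- (soundness) If $F(\sigma)=0$, every $w$ is accepted with probability at most $1/3$.

We take $p=1$ unless we say otherwise. Here $h,v\ge1$ are exact numbers of bits.

A scheme that outputs either a value or a rejection gives a scheme in our sense: accept when the output is $1$. Our model therefore covers the online and prescient schemes of [CCMT14]. If Prover may interleave her help with the stream at times of her choosing, then recording those times in $w$ multiplies $h$ by $O(\log m)$.

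A one-pass scheme is *post-stream* if the memory updates do not depend on $w$. This covers the model of [Gho20]. A post-stream scheme *with public coins* has a further random string $R_0$ that both parties see. The requirement is then that
$$\mathbb E_{R_0}\max_w\Pr_R[\text{accept}]$$
be at least $2/3$ when $F(\sigma)=1$ and at most $1/3$ when $F(\sigma)=0$.

### 1.2 Our Results and Techniques

**Results.** In the problem $\mathrm{IMM}_{n,k}$, the stream lists a vector $x\in\mathbb F_2^n$, then the entries of $n\times n$ matrices $A_1,\dots,A_k$, and then a vector $y$. The answer is $y^{\mathsf T}A_k\cdots A_1x$. Keeping the current vector and the next one solves it deterministically in $2n+O(\log(nk))$ bits. We prove our main theorem in Section 3.3.1.

**Theorem 1.1.** *Fix $\varepsilon>0$ and let $1\le k\le n$. Every $(h,v)$-scheme for $\mathrm{IMM}_{n,k}$ with $v\le(1-\varepsilon)n$ has*
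$$h=\Omega(\min\{n,\ kn/v\}).$$
*Every post-stream scheme with $v\le(1-\varepsilon)n$, even with public coins, has $hv=\Omega(kn)$. In particular, the total cost is $\Omega(\sqrt{kn})$, which is $\Omega(n)$ for $k=n$.*

So the square root is exceeded as soon as the number of matrices is unbounded. Our second theorem, proved in Section 3.3.2, allows proofs much longer than the space bound, allows many passes, and is tight up to an additive term.

**Theorem 1.2.** *For all $n,r\ge1$ there is an explicit Boolean function on streams of $m=\Theta(r^5n^3)$ bits with the following properties.*

1. *A deterministic one-pass polynomial-time algorithm computes it in $n+O(\log m)$ bits of space.*
2. *Every $p$-pass $(h,v)$-scheme for it with $hp\le r$ has $v\ge n-2\log m$.*

For $r\ge n$, the budget $r$ is $\Omega(m^{1/8})$. Even without a prover, this is a space lower bound that does not decay over polynomially many passes.

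Section 3.4 gives two applications. A *transfer stream* over $[n]$ has turnstile tokens $(j,\Delta)$, which add $\Delta$ to the frequency $f_j$, and tokens $(i\to j)$ with $i\ne j$, which add the current $f_i$ to $f_j$. In a stream of directed edges, a walk is *time-respecting* if its edges appear at increasing positions.

**Corollary 1.3.** *Each of the following problems has a deterministic one-pass algorithm with $n+O(\log n)$ bits of space on streams of length $O(n^3)$. For every fixed $\varepsilon>0$, every scheme for it with $v\le(1-\varepsilon)n$ has $h=\Omega(n)$.*

1. *Count the odd frequencies in a transfer stream over $[n]$.*
2. *Find the parity of the number of time-respecting walks between two given vertices of an $n$-vertex graph.*

**Corollary 1.4.** *Fix $\varepsilon>0$. Every $p$-pass $(h,v)$-scheme for $\mathrm{IMM}_{n,n^2}$ with $v\le(1-\varepsilon)n$ has $hpv=\Omega(n^2)$.*

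**Techniques.** We also begin by running $O(h)$ copies of Verifier, but we keep the copies separate. They form a *team* of small algorithms that read the same stream and pool their states only at the end. Together they have enough memory to store the current vector, which we call the *key*, many times over. The question is whether they can keep updating it without communicating. For a few steps they can, as sum-check schemes show.

We eliminate the members one at a time. Suppose that after $t$ matrices, the first $t$ members together know almost nothing about the key. Member $t+1$ has noticeably fewer than $n$ bits, so some uncertainty survives when we reveal its state too. Then the next matrix arrives. It has $n^2$ bits, more than the whole team can store, and the surviving uncertainty hides which part of it matters. The first $t+1$ members therefore know almost nothing about the new key.

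Each matrix thus restores the uncertainty that one more member removed. After $k$ matrices, a team with $\Omega(kn)$ bits in total has only an exponentially small advantage. This is small enough to survive the union bound over all proofs.

### 1.3 Related Work

Chakrabarti et al. [CCMT14] introduced the model and proved bounds of the form $hv=\Omega(N)$, building on Klauck [Kla03]. They also gave schemes for all frequency-based functions, which Ghosh [Gho20] simplified and improved to cost $O(n^{2/3}\log n)$ on streams of length $O(n)$. Gur and Raz [GR13] studied public coins. Cormode, Thaler and Yi [CTY11] showed that interaction gives polylogarithmic cost for every problem in logspace-uniform NC. This includes $\mathrm{IMM}$, so Theorem 1.1 cannot extend to protocols with polylogarithmically many rounds.

The closest lower bounds are for sparse Index [CCGT14], for connectivity and bipartiteness under XOR updates [Tha16], and for Equals-Index and problems it reduces to [GS24]. All are derived from two-party communication. For example, Thaler [Tha16] proves total cost $\Omega(n)$ for a problem with randomized space $\tilde O(n)$ and deterministic space $\Theta(n^2)$.

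For two parties, a counting argument gives non-explicit functions of linear MA cost [AW09]. An explicit bound above the square root of the input length is a long-standing open problem, which Gavinsky [Gav21] relates to Arthur–Merlin lower bounds. Multi-pass lower bounds derived from communication similarly lose a factor of the number of passes; see the discussion in [ACK19].

Several of our ingredients come from elsewhere.

- Amplifying Verifier to beat the number of proofs is the method of [Kla03].
- Running passes in parallel from guessed states is standard for branching programs [BSSW98].
- Using a short secret to extract fresh randomness from a string that is too long to store is the idea of the bounded-storage model [Mau92, Vad04], of [NZ96], and of alternating extraction [DP08].
- Our XOR step is an elementary one-pass analogue of the streaming XOR lemma of [AN21].
- For inputs of unbounded length, Krohn–Rhodes theory [KR65] shows that some automata cannot be assembled from smaller ones.

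What is new here is the member-by-member elimination of Lemma 3.3, which works on streams of polynomial length, and its use against schemes.

## 2 Preliminaries

We write $\log$ for the base-2 logarithm. For a nonnegative function $\mu$ on $\mathbb F_2^n$ and a set $U$, we write $\mu(U)=\sum_{s\in U}\mu(s)$. The preimage of a set $T$ under a map $\gamma$ is $\gamma^{-1}(T)$.

We use two standard consequences of Hoeffding's lemma.

**Fact 2.1** ([Hoe63]). *Let $Z=\sum_u\alpha_u\xi_u$, where the $\xi_u$ are independent random bits and the real weights satisfy $\sum_u\alpha_u^2\le\rho$. Then $\Pr[Z-\mathbb EZ\ge\lambda]\le e^{-2\lambda^2/\rho}$ for $\lambda\ge0$. If $Z_1,\dots,Z_J$ all have this form, with any dependence among them, then*
$$\mathbb E\max_j\,(Z_j-\mathbb EZ_j)\le\sqrt{(\rho/2)\ln J}.$$

**Teams.** An *observer* is a deterministic one-pass algorithm whose next state is an arbitrary function of its state, the current token and the position. A *team* is a collection of observers that read the same stream and never communicate. A *$(k,c,E)$-team* has at most $k$ observers, each with at most $c$ bits of memory, and at most $E$ bits in total. Several observers can always be bundled into one whose memory is the sum of theirs.

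A *verdict* is a function of the team's final states with values in $[-1,1]$. Given a distribution on streams, the team's *advantage* on $F$ is the maximum of $|\mathbb E[(-1)^Fg]|$ over verdicts $g$.

**Chains.** Let $\mathcal G$ be a distribution on descriptions of maps from $\mathbb F_2^n$ to itself. A *$k$-chain* is a sequence of *blocks* $(x,\gamma_1,\dots,\gamma_k,y)$. Its *keys* are $S_0=x$ and $S_t=\gamma_t(S_{t-1})$, and its *value* is $\langle y,S_k\rangle\in\mathbb F_2$. In a *random* chain, all blocks are independent, $x$ and $y$ are uniform, and each $\gamma_t$ is drawn from $\mathcal G$.

The problem $\mathrm{CHAIN}(\mathcal G,k,B)$ presents $B$ chains in a row and asks for the XOR of their values. We always measure advantage on $B$ independent random chains. We inspect the observers only between blocks. Our bounds therefore hold under any encoding that replaces each block by a string of tokens determined by that block and its position, with a length determined by the position alone.

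**Guessing from a list.** For jointly distributed $S$ and $M$, define
$$\operatorname{list}_L(S\mid M)=\max_T\ \Pr[S\in T(M)],$$
where $T$ ranges over functions that assign a set of size at most $L$ to each value of $M$.

## 3 Lower Bounds for Chain Problems

Section 3.1 turns a scheme into a team with noticeable advantage. Section 3.2 bounds the advantage of every team when the maps satisfy one condition. Section 3.3 verifies that condition for two families of maps, and Section 3.4 derives the applications.

### 3.1 From Schemes to Teams

**Lemma 3.1.** *Fix any distribution on streams, and let $d=65h$.*

*(a) If $F$ has a $p$-pass $(h,v)$-scheme, then some team of $dp$ observers with $v$ bits each has advantage at least $2^{-h-3-d(p-1)v}$.*

*(b) If $F$ has a post-stream $(h,v)$-scheme with public coins, then some team of $d$ observers with $v$ bits each has advantage at least $1/9$.*

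*Proof.* (a) If $\Pr[F=1]<1/4$, a constant verdict has advantage more than $1/2$. Otherwise, some proof $w$ satisfies the completeness condition on a set of yes-streams of probability at least $2^{-h-2}$.

Run Verifier on $w$ with $d$ independent random strings. Let $g\in\{0,1\}$ indicate that at least half of the runs accept. By Fact 2.1, on each stream of that set and on each no-stream,
$$\Pr[g\ne F]\le e^{-d/18}\le2^{-5h}\le2^{-h-4}.$$
Hence
$$\Pr[F=1,g=1]-\Pr[F=0,g=1]\ \ge\ 2^{-h-2}(1-2^{-h-4})-2^{-h-4}\ \ge\ 2^{-h-3}.$$
Fix the random strings so that this inequality still holds.

Let $\tau$ prescribe a memory state for each run at the end of each of its first $p-1$ passes. There are $2^{d(p-1)v}$ choices of $\tau$. Let $g_\tau$ equal $g$ when the runs do reach these states, and $0$ otherwise. Then $g=\sum_\tau g_\tau$, so some $\tau$ has
$$|\mathbb E[(-1)^Fg_\tau]|\ge2^{-h-3-d(p-1)v}.$$

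It remains to see that $g_\tau$ is a verdict. Use one observer for each pass of each run. A first-pass observer starts in Verifier's initial state, and every other observer starts in the state that $\tau$ prescribes for the end of the preceding pass. Then $g_\tau=1$ exactly when each observer for the first $p-1$ passes ends in its prescribed state and at least half of the last-pass observers accept.

(b) Run Verifier with one public string $R_0$ and $d$ independent private strings. The $d$ final states do not depend on the proof. They determine, for every $w$, the fraction $\hat a_w$ of runs that accept $w$.

Fix the stream and $R_0$, and put $a_w=\mathbb E\hat a_w$. Fact 2.1, applied to the $2^{h+1}$ variables $\pm\hat a_w$, gives
$$\mathbb E\max_w|\hat a_w-a_w|\le\sqrt{\frac{(h+1)\ln2}{2d}}\le\sqrt{\frac{\ln 2}{65}}<\frac19 .$$
So, over all the coins, $g=\max_w\hat a_w$ has mean at least $5/9$ on every yes-stream and at most $4/9$ on every no-stream. Thus $\mathbb E[(-1)^F(1-2g)]\ge1/9$. Fixing the coins gives the required team, with verdict $1-2g$. ∎

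### 3.2 Teams Lose Track of the Key

We need a random map to send a well-spread key outside all the lists that a team could possibly name.

**Definition 3.2.** The distribution $\mathcal G$ is *$(c,E,\delta)$-evasive* if there is an integer $L\ge1$ with $2^cL\le\delta2^n$ for which the following holds. For every $\mu:\mathbb F_2^n\to[0,1/L]$ of total mass at most $1$, and every family $\mathcal T$ of at most $2^E$ sets of size at most $2^cL$,
$$\mathbb E_{\gamma\sim\mathcal G}\ \max_{T\in\mathcal T}\ \mu(\gamma^{-1}(T))\le\delta .$$

The next lemma is the core of the paper. It allows the total memory $E$ to be much larger than the key length $n$.

**Lemma 3.3.** *Let $\mathcal G$ be $(c,E,\delta)$-evasive. Suppose a $(k,c,E)$-team starts in any fixed states and reads the blocks $x,\gamma_1,\dots,\gamma_k$ of a random chain. If $M$ is the resulting tuple of states, then*
$$\operatorname{list}_1(S_k\mid M)\le(k+1)\delta.$$

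*Proof.* Add observers without memory so that there are exactly $k$. Let $M_t^j$ be the tuple of states of the first $j$ observers just after block $\gamma_t$, or just after $x$ when $t=0$. Take $L$ from Definition 3.2, and put
$$q_t=\operatorname{list}_{2^cL}(S_t\mid M_t^t).$$
The tuple $M_0^0$ is empty and $S_0$ is uniform, so $q_0\le2^cL/2^n\le\delta$. We show that $q_{t+1}\le q_t+\delta$ for $0\le t<k$. The lemma then follows from $\operatorname{list}_1(S_k\mid M)\le q_k$.

*Revealing one more observer.* Write $W=M_t^{t+1}$. For each value $z$ of $W$, let $U(z)$ consist of the $L$ likeliest values of $S_t$ given $W=z$.

The variable $W$ consists of $M_t^t$ and one more state, which has at most $2^c$ values. Take the union of the sets $U(z)$ over those values. This union has size at most $2^cL$, depends only on $M_t^t$, and contains $U(W)$. Therefore
$$\Pr[S_t\in U(W)]\le q_t. \tag{1}$$

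*Reading one more map.* Define $\mu_z(s)=\Pr[S_t=s\mid W=z]$ for $s\notin U(z)$, and $\mu_z(s)=0$ for $s\in U(z)$. By the choice of $U(z)$, every value of $\mu_z$ is at most $1/L$.

Let $T(\cdot)$ be a list function that attains $q_{t+1}$, and let $\mathcal T$ be its range. The team has at most $E$ bits, so $|\mathcal T|\le2^E$.

Condition on $W=z$ and $\gamma_{t+1}=\gamma$. This determines $M_{t+1}^{t+1}$, because the first $t+1$ observers use only their own states and the new block. Hence $T(M_{t+1}^{t+1})$ is a fixed member of $\mathcal T$. Moreover, $\gamma_{t+1}$ is independent of $(W,S_t)$, so the conditional law of $S_t$ is its law given $W=z$ alone. It follows that
$$\Pr\big[S_{t+1}\in T(M_{t+1}^{t+1}),\ S_t\notin U(W)\big]\ \le\ \mathbb E_{z}\,\mathbb E_\gamma\max_{T'\in\mathcal T}\mu_z(\gamma^{-1}(T'))\ \le\ \delta. \tag{2}$$
Adding (1) and (2) gives $q_{t+1}\le q_t+\delta$. ∎

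**Lemma 3.4.** *If $\mathcal G$ is $(c,E,\delta)$-evasive, then every $(k,c,E)$-team has advantage at most $((k+1)\delta)^{B/2}$ on $\mathrm{CHAIN}(\mathcal G,k,B)$.*

*Proof.* Put $\beta=\sqrt{(k+1)\delta}$. First consider one chain, read from any fixed starting states. Let $M$ be as in Lemma 3.3, and let $\nu_M$ be the law of $S_k$ given $M$.

Any verdict $g$ is a function of $(M,y)$, and $y$ is uniform and independent of $(M,S_k)$. The Cauchy–Schwarz inequality and Parseval's identity give
$$\big|\mathbb E[(-1)^{\langle y,S_k\rangle}g]\big|^2\le\mathbb E_{M,y}\Big(\sum_s\nu_M(s)(-1)^{\langle y,s\rangle}\Big)^2=\mathbb E_M\sum_s\nu_M(s)^2 .$$
The right side is at most $\mathbb E_M\max_s\nu_M(s)=\operatorname{list}_1(S_k\mid M)\le\beta^2$.

Now consider $B$ chains. Let $\chi_i$ be $-1$ raised to the value of chain $i$. Let $Z_i$ be the team's states after chain $i$, with $Z_0$ the initial states. Given a verdict $g$, define $g_B=g$ and
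$$g_{i-1}(z)=\mathbb E[\chi_i\,g_i(Z_i)\mid Z_{i-1}=z].$$
The one-chain bound holds for all starting states, so $\|g_{i-1}\|_\infty\le\beta\|g_i\|_\infty$. The chains are independent, so $\mathbb E[\chi_1\cdots\chi_B\,g(Z_B)]=g_0(Z_0)$. This has absolute value at most $\beta^B$. ∎

### 3.3 Two Evasive Families

#### 3.3.1 Iterated Matrix Multiplication

**Lemma 3.5.** *For every integer $1\le a\le n/3$, the uniform distribution on invertible $n\times n$ matrices over $\mathbb F_2$ is $(n-3a,\ a^2/2,\ 2^{3-a/2})$-evasive.*

*Proof.* Take $L=2^{2a}$. The sets in Definition 3.2 then have size at most $2^{n-a}$, which is at most $2^{3-a/2}\cdot2^n$ as required. Fix $\mu$ and $\mathcal T$.

First let $A$ be uniform among all matrices. For $T\in\mathcal T$, put $X_T=\mu(\{s:As\in T\})$. For $1\le j\le a$,
$$\mathbb EX_T^j=\sum_{s_1,\dots,s_j}\mu(s_1)\cdots\mu(s_j)\Pr[As_1,\dots,As_j\in T].$$
Fix $s_1,\dots,s_{j-1}$. Their span has at most $2^a$ points, so its $\mu$-mass is at most $2^a/L=2^{-a}$. If $s_j$ lies outside the span, then $As_j$ is uniform and independent of $As_1,\dots,As_{j-1}$. It then lies in $T$ with probability at most $2^{-a}$.

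Summing over the two cases gives $\mathbb EX_T^j\le2^{1-a}\,\mathbb EX_T^{j-1}$. Hence $\mathbb EX_T^a\le2^{(1-a)a}$, and by Jensen's inequality,
$$\mathbb E\max_{T\in\mathcal T}X_T\le\Big(\sum_{T\in\mathcal T}\mathbb EX_T^a\Big)^{1/a}\le2^{a/2}\cdot2^{1-a}=2^{1-a/2}.$$

A uniform matrix is invertible with probability $\prod_{i=1}^n(1-2^{-i})>1/4$. Conditioning on this event multiplies the expectation of a nonnegative variable by at most $4$. ∎

We now prove Theorem 1.1. We may assume that $\varepsilon\le1/2$ and that $n$ is large. Put
$$a=\lfloor\varepsilon n/3\rfloor,\qquad c=n-3a .$$
Then $c\ge(1-\varepsilon)n\ge n/2$, and in particular $c\ge v$. Let $\mathcal G$ be the distribution of Lemma 3.5. A scheme for $\mathrm{IMM}_{n,k}$ is also a scheme for $\mathrm{CHAIN}(\mathcal G,k,1)$.

Since $k\le n$, we have $a^2=\Omega(kn)$. So either $hv=\Omega(kn)$ and we are done, or
$$65hv\le\min\{kn/4,\ a^2/2\}. \tag{3}$$

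Assume (3), and take the $65h$ observers given by Lemma 3.1. A bundle of at most $c$ bits can hold $\lfloor c/v\rfloor\ge c/(2v)\ge n/(4v)$ of them. By (3), $k$ bundles hold them all, and they form a $(k,c,a^2/2)$-team. By Lemmas 3.4 and 3.5, the advantage of this team is at most
$$\sqrt{(k+1)2^{3-a/2}}\ \le\ 2^{-a/4+O(\log n)} .$$

For a general scheme, Lemma 3.1(a) makes the advantage at least $2^{-h-3}$. Therefore $h\ge a/4-O(\log n)=\Omega(n)$. For a post-stream scheme with public coins, Lemma 3.1(b) makes it at least $1/9$. This is impossible for large $n$, so (3) fails and $hv=\Omega(kn)$.

For the total cost, take $\varepsilon=1/2$. One of $v>n/2$, $h=\Omega(n)$ and $hv=\Omega(kn)$ must hold, and each gives $h+v=\Omega(\sqrt{kn})$. This proves Theorem 1.1. ∎

*Remark (two-party cuts are easy).* Cut a stream for $\mathrm{IMM}_{n,k}$ anywhere, and give the prefix to Alice and the suffix to Bob. Suppose the cut falls in $A_t$. Write $A_t=A'+A''$, where $A'$ holds Alice's entries and $A''$ holds Bob's. Alice knows $s=A_{t-1}\cdots A_1x$, and Bob knows $u=(y^{\mathsf T}A_k\cdots A_{t+1})^{\mathsf T}$. The answer is
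$$\langle A's,u\rangle+\langle s,(A'')^{\mathsf T}u\rangle,$$
an inner product of two $2n$-bit vectors. A cut inside $x$ or $y$ likewise gives an inner product of length $n+1$. So every cut has an online MA protocol of cost $O(\sqrt n\log n)$ [AW09, CCMT14]. No lower bound for a two-party cut could give Theorem 1.1.

#### 3.3.2 Many Passes and Long Proofs

A *hashed lookup* consists of a matrix $H\in\mathbb F_2^{\ell\times n}$ followed by a table $P:\mathbb F_2^\ell\to\mathbb F_2^n$, both listed row by row. It describes the map $\gamma(s)=P(Hs)$. Write $q=2^\ell$ for the number of rows of the table. In a random lookup, $H$ and all rows of $P$ are uniform and independent.

**Lemma 3.6.** *If $2\ell\le n$ and $E\ge1$, a random hashed lookup is $(n-2\ell,\ E,\ 2\sqrt{E/q})$-evasive.*

*Proof.* Take $L=q$. The sets in Definition 3.2 then have density at most $1/q\le2\sqrt{E/q}$. Fix $\mu$ and $\mathcal T$.

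For a fixed $H$, put $\alpha_u=\mu(\{s:Hs=u\})$. Then
$$\mu(\gamma^{-1}(T))=\sum_u\alpha_u\,\mathbf 1[P(u)\in T].$$
This is a weighted sum of independent bits with mean at most $1/q$. By Fact 2.1,
$$\mathbb E_P\max_{T\in\mathcal T}\mu(\gamma^{-1}(T))\le\frac1q+\sqrt{\frac E2\sum_u\alpha_u^2}.$$

Two distinct keys have the same image under $H$ with probability $1/q$. Therefore
$$\mathbb E_H\sum_u\alpha_u^2\le\sum_s\mu(s)^2+\frac1q\le\frac2q .$$
Averaging over $H$ with Jensen's inequality gives the bound $1/q+\sqrt{E/q}\le2\sqrt{E/q}$. ∎

We now prove Theorem 1.2. Given $n$ and $r$, set
$$k=65r,\qquad E=kn,\qquad B=2kn,\qquad \ell=\lceil\log(256k^3n)\rceil .$$
The function is $\mathrm{CHAIN}(\mathcal G,k,B)$, where $\mathcal G$ is the random hashed lookup. The stream length is
$$m=B\big(2n+kn(\ell+q)\big)=\Theta(r^5n^3),$$
and $\ell\le\log m$.

**The algorithm.** Store the current key $s$. While $H$ passes, compute the address $u=Hs$ in $\ell$ further bits. While $P$ passes, overwrite $s$ with row $u$. While $y$ passes, add $\langle y,s\rangle$ to a running parity. Together with the position counters, this takes $n+O(\log m)$ bits.

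**The lower bound.** Suppose a $p$-pass $(h,v)$-scheme has $hp\le r$ and $v\le n-2\ell$. Lemma 3.1(a) gives $65hp\le k$ observers with $v$ bits each. They form a $(k,n-2\ell,E)$-team, and their advantage is at least
$$2^{-h-3-65hpv}\ge2^{-r-3-kn}>2^{-2kn}.$$

On the other hand, Lemma 3.6 applies with $\delta=2\sqrt{kn/q}\le1/(8k)$, so $(k+1)\delta\le1/4$. By Lemma 3.4, the advantage is at most $(1/4)^{B/2}=2^{-2kn}$. This contradiction shows that $v>n-2\ell\ge n-2\log m$, which proves Theorem 1.2. ∎

### 3.4 Special Instances and Applications

The proof of Theorem 1.1 used only invertible matrices, and it holds under any block-by-block encoding. This lets us apply it to problems whose natural algorithm keeps exactly one copy of the key.

**Corollary 1.3** (restated). *Counting the odd frequencies in a transfer stream, and counting time-respecting walks modulo $2$, each take $n+O(\log n)$ bits of deterministic space. For either problem, $v\le(1-\varepsilon)n$ forces $h=\Omega(n)$ on streams of length $O(n^3)$.*

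*Proof.* For the first problem, the algorithm stores each frequency modulo $2$. For the lower bound, put $n'=n-1$. We encode an $n'$-chain of invertible $n'\times n'$ matrices as follows.

- The block $x$ becomes the tokens $(j,x_j)$ for $j\le n'$.
- Gaussian elimination writes each matrix as a product of at most $(n')^2$ row additions. Modulo $2$, a row addition is a transfer, so the matrix becomes a sequence of transfers.
- The block $y$ becomes the transfers $(j\to n)$ for those $j\le n'$ with $y_j=0$.

We pad the blocks to fixed lengths with the token $(1,0)$. The stream has length $O(n^3)$. If $S$ is the last key, the number of odd frequencies is congruent modulo $2$ to
$$\sum_{j\le n'}S_j+\sum_{j:\,y_j=0}S_j\ \equiv\ \langle y,S\rangle .$$
For large $n$ we have $(1-\varepsilon)n\le(1-\varepsilon/2)n'$. The proof of Theorem 1.1, with $k=n'$, now gives $h=\Omega(n)$.

For the second problem, let $f_j$ be the number of time-respecting walks from the source to $j$ seen so far. An arriving edge $(i,j)$ adds $f_i$ to $f_j$, so storing the parities again suffices.

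For the lower bound, use $n'=n-4$ working vertices, a source, a sink and two dummy vertices. Encode $x$ by edges from the source to each $j$ with $x_j=1$. Encode the matrices as above, with edges in place of transfers. Encode $y$ by edges to the sink from each $j$ with $y_j=1$. Pad with copies of an edge between the dummy vertices. The number of walks from source to sink is congruent to $\langle y,S\rangle$ modulo $2$, and the same argument applies. ∎

With singular matrices allowed, one long product can hold many chains. This gives the multi-pass bound.

**Corollary 1.4** (restated). *Every $p$-pass $(h,v)$-scheme for $\mathrm{IMM}_{n,n^2}$ with $v\le(1-\varepsilon)n$ has $hpv=\Omega(n^2)$.*

*Proof.* Assume that $\varepsilon\le1/2$ and that $n$ is large. Put $n'=n-2$, $a=\lfloor\varepsilon n'/6\rfloor$ and $c=n'-3a$. Then $c\ge v$ and $c\ge n'/2$. Let $\mathcal G$ be uniform on invertible $n'\times n'$ matrices. We encode $\mathrm{CHAIN}(\mathcal G,n',n')$.

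Write a vector of $\mathbb F_2^n$ as $(s,b,z)$, with $s\in\mathbb F_2^{n'}$. Start from $(0,1,0)$. Replace the blocks $x$, $A$ and $y$ by the linear maps that send $(s,b,z)$ to
$$(bx,\,b,\,z),\qquad(As,\,b,\,z),\qquad(s,\,b,\,z+\langle y,s\rangle),$$
respectively. This uses $n'(n'+2)\le n^2$ matrices, and we pad with identity matrices. The final $z$ is the XOR of the values of the chains, and the last vector of the stream selects it.

Suppose that $65hpv\le a^2/8$. As in Section 3.3.1, the observers of Lemma 3.1(a) can be bundled into an $(n',c,a^2/2)$-team. Its advantage is at least $2^{-3-65hpv}\ge2^{-3-a^2/8}$. By Lemmas 3.4 and 3.5, its advantage is at most
$$\big((n'+1)2^{3-a/2}\big)^{n'/2}=2^{-an'/4+O(n\log n)}.$$
Since $n'\ge a=\Omega(n)$, these bounds conflict for large $n$. Hence $hpv>a^2/520=\Omega(n^2)$. ∎

## 4 Conclusions and Open Problems

The quadratic saving that annotations give for many streaming problems is not a general feature of the model. Some simple problems admit no scheme that is asymptotically cheaper than the obvious deterministic algorithm. For one of them, polynomially long proofs and polynomially many passes save only logarithmically many bits. The reason is invisible to two-party reductions: the copies of Verifier can jointly store the state of the computation, but they cannot keep updating it.

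The main remaining question is the plain turnstile case of [Gho20], with $N$ read as deterministic space. Is there an explicit function of the frequency vector whose total cost is $\omega(\sqrt N)$ on streams of polynomial length? Lemma 3.3 has no direct analogue there, because observers can divide the coordinates among themselves and track the vector forever. A proof would have to use the fact that each copy of Verifier contributes only one bit to the final decision.

Our method also needs each map to be longer than the memory of the whole team. It therefore cannot give a total cost above $\sqrt m$, and we do not know any explicit streaming problem with such a cost. A more approachable question is how many matrices Theorem 1.1 really needs. Does $\mathrm{IMM}_{n,k}$ have total cost $n^{1-o(1)}$ already for $k=n^{o(1)}$?
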